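# Testing minor-closed properties with Õ(1/ε²) queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every minor-closed property of graphs of maximum degree $d$ can be tested with $O(\log^5(1/\varepsilon)/(d\varepsilon^2)+1/\varepsilon)$ queries. The best previous bound, even for planarity, was $d\,\varepsilon^{-c}$, with an exponent that its authors estimate to exceed 100. Our bound also holds for every monotone additive property that excludes a minor. For that family we prove it optimal in both $d$ and $\varepsilon$, for small $\varepsilon$ and up to the logarithmic factor. We also obtain a partition oracle with $\tilde O(\varepsilon^{-4})$ queries.

## 1. Introduction

We use the bounded-degree model of Goldreich and Ron [GR]. The input is a simple graph $G$ on $V=[n]$ with maximum degree at most $d$. A query to a *slot* $(v,i)\in V\times[d]$ returns the $i$th neighbour of $v$, or $\bot$ if $\deg(v)<i$.

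The graph is *$\varepsilon$-far* from a property $\mathcal P$ if more than $\varepsilon dn$ edges must be changed to put it in $\mathcal P$. A *tester* accepts members of $\mathcal P$ and rejects $\varepsilon$-far graphs, each with probability at least $2/3$. Throughout, $0<\varepsilon\le 1/2$ and $r\ge3$. A property is *monotone additive* if it contains $K_1$ and is closed under subgraphs and disjoint unions.

### Previous results

Benjamini, Schramm and Shapira [BSS] proved that minor-closed properties are testable with a number of queries triply exponential in $1/\varepsilon$. Hassidim, Kelner, Nguyen and Onak [HKNO] introduced partition oracles and obtained a single exponential. Levi and Ron [LR] obtained a quasipolynomial.

Kumar, Seshadhri and Stolman [KSS19] gave the first polynomial bound: $d(r/\varepsilon)^c$ queries for excluding an $r$-vertex minor. They state that their $c$ is likely more than 100, and ask for a better bound even for planarity.

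They later built a polynomial partition oracle [KSS21], which yields polynomial testers for monotone additive properties of minor-free graphs. Its exponents are larger: it uses diffusions truncated at $d^{-60}\varepsilon^{3000}$. Levi and Shoshan [LS] derived a cheaper "covering" oracle from the decomposition of [KSS19]. Kumar, Lahiri and Seshadhri [KLS] shortened the random seed of [KSS21]. To our knowledge, the testing bound of [KSS19] has not been improved.

### New results

Put
$$Q=\frac{\log^5(1/\varepsilon)}{d\varepsilon^2}+\frac1\varepsilon .$$

**Theorem 1.** Every minor-closed property has a tester that makes $O(Q)$ queries and runs in $\mathrm{poly}(1/\varepsilon)$ time, for all $n$ and $d$. The constant in the query bound is polynomial in the total size of the forbidden minors.

Thus $\tilde O(\varepsilon^{-2})$ queries suffice whatever the degree bound is.

**Theorem 2.** Let $\mathcal P$ be monotone additive. If all its members are $K_r$-minor-free, then $\mathcal P$ has a tester with $O(r^7Q)$ queries. If instead the input is promised to be $K_r$-minor-free, the same bound holds with one-sided error.

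**Theorem 3.** There is an absolute $c>0$ such that, for every $d\ge6$, some monotone additive class of planar graphs requires $c/(d\varepsilon^2)$ queries to test, for all $\varepsilon\le c/d^2$ and all sufficiently large $n$.

**Theorem 4.** Fix $r$. There is $K=O(1+\log^3(1/\varepsilon)/(d\varepsilon^2))$ with the following property. Every $K_r$-minor-free $G$ has a partition, determined by $G$ and a random seed, such that:

- every part has at most $K$ vertices;
- with probability at least $9/10$, at most $\varepsilon dn$ edges are cut;
- given $v$, a label identifying its part can be computed with $O(K\log(1/\varepsilon))$ queries, and the whole part with $O(K^2\log(1/\varepsilon))$ queries.

Theorem 3 shows that Theorem 2 is tight up to logarithms. Its class is not minor-closed, and we do not claim that the exponent 2 is optimal for planarity itself. For planarity and constant $d$, the remaining gap is between the trivial $\Omega(1/\varepsilon)$ and our $\tilde O(\varepsilon^{-2})$.

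### Method and credit

As in [KSS19], we check that random walks do not spread, and we search for minors in the regions they explore. For constant $d$, the analysis has three steps.

1. In a minor-free graph, walks of length about $t$ are confined to $K$ vertices from all but an $O(t/K)$ fraction of starting points. Exploring at scale $t$ therefore costs $\tilde O(t)$ on average.
2. In any graph, the level sets of these walks form a fractional cover that cuts edges with *mean square* weight $\tilde O(1/t)$.
3. We take about $T/t$ samples at every dyadic scale $t\le T\approx\varepsilon^{-2}$. This certifies that scale $t$ handles all but a $t/T$ fraction of the graph. The rest falls back to smaller scales. By Cauchy–Schwarz, each scale cuts an $\tilde O(\sqrt{t/T}\cdot\sqrt{1/t})=\tilde O(T^{-1/2})$ fraction of the edges.

Several tools are adapted from earlier work, and we prove the versions we need.

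- Lemma 5 is the push algorithm of Andersen, Chung and Lang [ACL].
- Lemma 7 is a variant of the spreading weights of [BLR, KLPT], using almost-embeddings as in [KL, KS]. Lee [Lee] used such weights to control random walks.
- The random Lipschitz function in Section 3 is Rao's [Rao].
- Section 4 uses an estimate related to the entropy method [BDKY], and correlated rounding in the style of [KT].
- Exploring from the endpoint of a first walk appears in [LS].
- Section 8 uses the standard dual-distance argument [BHR].

### Results used without proof

**(F1)** [Ko, Th] Every $K_r$-minor-free graph has average degree at most $\rho_r$, where $1\le\rho_r=O(r\sqrt{\log r})$.

**(F2)** [CF, Theorem 1], improving [KPR]. There is $1\le\beta=O(\log r)$ such that every $K_r$-minor-free graph with positive edge lengths has a random vertex partition with two properties. Every part has diameter at most $1/2$ in the shortest-path metric. For each $v$, the ball of radius $1/\beta$ about $v$ lies in one part with probability at least $1/2$.

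**(F3)** [JLS] From an $n$-vertex $K_r$-minor-free graph of maximum degree $d$, with $n\ge2$, one can delete $O(r^2(\log r)^{1/4}\sqrt{dn})$ edges so that all components have at most $n/2$ vertices.

**(F4)** [RS] A minor-closed property has finitely many minimal forbidden minors, and is decidable in polynomial time.

## 2. Local diffusion

Isolated vertices will be singleton parts of every partition. We omit them from all matrices and sums, and assume that $G$ has an edge.

Write $\operatorname{vol}(S)=\sum_{v\in S}\deg(v)$ and $x_+=\max(x,0)$. Let $D$ be the diagonal degree matrix, $L$ the Laplacian, and $W=I-D^{-1}L$ the random walk matrix. For an integer $t\ge1$, define
$$\Gamma_t=(D+tL)^{-1}=\frac1{1+t}\sum_{j\ge0}\Big(\frac t{1+t}\Big)^jW^jD^{-1}.$$
This matrix is symmetric and nonnegative, and
$$\sum_s\deg(s)\,\Gamma_t(v,s)=1. \tag{1}$$
The summand is the probability that a walk from $v$, of geometric length with mean $t$, ends at $s$.

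Call $h\ge0$ a *$(t,s)$-subsolution* if $(D+tL)h\le\mathbf 1_s$ entrywise. Multiplying by $\Gamma_t$ shows that then $h\le\Gamma_t(s,\cdot)\le1$. The function $\Gamma_t(s,\cdot)$ is itself a subsolution.

**Lemma 5.** Given $s$ and integers $t,K\ge1$, a deterministic procedure uses at most $8K$ queries and $\mathrm{poly}(t,K)$ time to compute a $(t,s)$-subsolution $g=g_{t,K,s}$ with
$$\Gamma_t(s,\cdot)-1/K\le g\le\Gamma_t(s,\cdot).$$
It reads the whole adjacency list of every vertex in $\operatorname{supp}g$.

*Proof.* Start with $g=0$ and maintain the residual $z=\mathbf 1_s-(D+tL)g$. While some $u$ has $z(u)\ge\deg(u)/K$, *push* $u$: increase $g(u)$ by $1/(2(1+t)K)$.

A push lowers $z(u)$ by $\deg(u)/(2K)$ and raises $z$ at the neighbours of $u$. It lowers $\sum z$ by $\deg(u)/(2(1+t)K)$. Hence $z\ge0$ and $\sum z\le1$ throughout, and there are at most $2(1+t)K$ pushes. At the end, $\Gamma_t(s,\cdot)-g=\Gamma_tz$, whose entries lie in $[0,1/K]$ by (1).

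Once $u$ has been pushed, $z(u)\ge\deg(u)/(2K)$ forever. So $\operatorname{vol}(\operatorname{supp}g)\le2K$.

To test the push condition at a vertex with $z(u)>0$, read its list up to the first $\bot$ or position $\lfloor Kz(u)\rfloor+1$, remembering all answers. Pushed vertices cost at most $\deg(u)+1$ queries each, so at most $4K$ in total. At most $2K+1$ other vertices have positive residual, and their residuals never decrease. They cost at most $K+(2K+1)$ queries in total. ∎

## 3. Walks in minor-free graphs are confined

Call $v$ *$(t,K)$-confined* if
$$\sum_s\deg(s)\big(\Gamma_t(v,s)-3/K\big)_+\ge\tfrac12 .$$

**Proposition 6.** There is an integer $A=O(r^4\log^3r)$ such that, in every $K_r$-minor-free $G$ and for all $t,K\ge1$, the vertices that are not $(t,K)$-confined have volume at most $(Adt/K)\operatorname{vol}(V)$.

Let $\sigma=\rho_{r^2}$. We first construct vertex weights under which all unit balls are small.

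**Lemma 7.** Let $G$ be $K_r$-minor-free and $k>0$. There is $\omega:V\to\mathbb R_{\ge0}$ with $\|\omega\|_2^2\le9\sigma^2\operatorname{vol}(V)/k$ such that, for every $u$, the vertices reachable from $u$ by a path of total vertex weight less than 1 have volume less than $k$.

*Proof.* Call a random directed simple path $\gamma$ (possibly a single vertex) *spread* if, for all $u,v$,
$$\Pr[\gamma\text{ goes from }u\text{ to }v]\le\Pr[\gamma\text{ starts at }u]\cdot\deg(v)/k. \tag{2}$$
Its *load* is the vector $x\mapsto\Pr[x\in\gamma]$. The constraints (2) are linear in the law of $\gamma$, so the loads of spread paths form a compact convex set $\mathcal C$.

It suffices to find $\omega\ge0$, within the norm bound, with $\langle\omega,c'\rangle\ge1$ for all $c'\in\mathcal C$. Indeed, suppose a set of volume at least $k$ were reachable from $u$ by paths of weight less than 1. Choosing an endpoint in it proportionally to degree would give a spread path of expected weight less than 1.

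If $\mathcal C$ is empty, take $\omega=0$. Otherwise let $c$ be its point of least Euclidean norm, and take $\omega=c/\|c\|^2$. Convexity gives $\langle\omega,c'\rangle\ge1$ on $\mathcal C$. Put $\alpha=k/\operatorname{vol}(V)$. Summing (2) shows $\alpha\le1$. It remains to prove $\|c\|^2\ge\alpha/(9\sigma^2)$.

*A random bipartite graph.* Let $\gamma$ be a spread path with load $c$. Let $\pi(u)$ be the law of its start and $F(u,v)$ the joint law of its ends. Set $a=\lceil2\sigma/\alpha\rceil\le3\sigma/\alpha$. Independently draw $u_1,\dots,u_a$ from $\pi$, and $v_1,\dots,v_a$ proportionally to degree.

Given these, treat the pairs $(i,j)$ independently. Activate $(i,j)$ with probability
$$\frac{kF(u_i,v_j)}{\pi(u_i)\deg(v_j)},$$
which is at most 1 by (2). Give each active pair a path drawn from the law of $\gamma$ conditioned on the ends $u_i,v_j$.

Unconditionally, each pair is active with probability $\alpha$, and its path then has the law of $\gamma$. The outcomes for $(i,j)$ and $(i',j')$ are independent when $i\ne i'$ and $j\ne j'$. So two such pairs are both active, with intersecting paths, with probability at most $\alpha^2\|c\|^2$.

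Delete one pair from each such conflict. The remaining active pairs are the edges of a bipartite graph $H$ on $2a$ indices. Edges of $H$ with no common end have disjoint paths in $G$, and
$$\mathbb E|E(H)|\ge a^2\alpha-\tfrac12a^4\alpha^2\|c\|^2. \tag{3}$$

*$H$ has no $K_{r^2}$ minor.* Suppose it has one, with branch sets $X_{xy}$ for $x,y\in[r]$. Each $X_x=\bigcup_yX_{xy}$ induces a connected subgraph with at least one edge. Let $Y_x\subseteq V$ be the union of the paths of its edges. The sets $Y_x$ are connected and pairwise disjoint.

For $x<y$, choose an edge of $H$ between $X_{xy}$ and $X_{yx}$. The chosen edges form a matching, so their paths are pairwise disjoint. The path for $x,y$ joins $Y_x$ to $Y_y$ and avoids every other $Y_z$. This gives a $K_r$ minor in $G$, a contradiction.

By (F1), $|E(H)|\le\sigma a\le a^2\alpha/2$ always. With (3), this gives $\|c\|^2\ge1/(a^2\alpha)\ge\alpha/(9\sigma^2)$. ∎

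*Proof of Proposition 6.* Let $k=K/24$. We will have $A\ge24$, so the claim is trivial if $k<d$. Assume $k\ge d$, and take $\omega$ from Lemma 7.

Give each edge the length $\operatorname{len}(uv)=\omega(u)+\omega(v)+\xi$. We have $\sum_{uv\in E}(\omega(u)+\omega(v))^2\le2d\|\omega\|^2$. So for small enough $\xi>0$,
$$\sum_e\operatorname{len}(e)^2\le20\sigma^2d\operatorname{vol}(V)/k .$$
A path with at least one edge has vertex weight at most its length. Hence $\operatorname{Ball}(v)=\{s:\operatorname{dist}(v,s)<1\}$ has volume at most $k+d\le K/12$.

Draw a partition $P$ from (F2), and an independent uniform bit $b_S$ for each part $S$. Writing $P(v)$ for the part of $v$, define
$$f(v)=b_{P(v)}\min\{1/\beta,\ \operatorname{dist}(v,V\setminus P(v))\}.$$
Then $|f(u)-f(v)|\le\operatorname{len}(uv)$ on every edge. Inside a part this is the triangle inequality. Across parts, both values lie in $[0,\operatorname{len}(uv)]$.

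If $s\notin\operatorname{Ball}(v)$, then $s$ and $v$ lie in different parts. With probability at least $1/8$ we have $f(v)=1/\beta$ and $f(s)=0$. Thus $\mathbb E(f(v)-f(s))^2\ge1/(8\beta^2)$.

For every $f$,
$$\sum_{v,s}\deg(v)\deg(s)\Gamma_t(v,s)(f(v)-f(s))^2=2f^{\top}(D-D\Gamma_tD)f\le2t\,f^{\top}Lf .$$
The equality uses (1). The inequality is $1-(1+t\lambda)^{-1}\le t\lambda$, applied to the eigenvalues $\lambda\ge0$ of $D^{-1/2}LD^{-1/2}$.

Let $\operatorname{out}(v)=\sum_{s\notin\operatorname{Ball}(v)}\deg(s)\Gamma_t(v,s)$. Taking expectations over $f$ gives
$$\sum_v\deg(v)\operatorname{out}(v)\le16\beta^2t\sum_e\operatorname{len}(e)^2\le320\beta^2\sigma^2dt\operatorname{vol}(V)/k .$$
If $\operatorname{out}(v)\le1/4$, then $v$ is confined, because its ball contributes at least $3/4-(3/K)(K/12)=1/2$. Markov's inequality finishes the proof, with $A=\lceil4\cdot320\cdot24\,\beta^2\sigma^2\rceil$. ∎

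## 4. Rounding across scales

In this section $G$ is arbitrary. Let $T$ be a power of two, and call $t\in\{1,2,4,\dots,T\}$ a *scale*. Fix $\tau\in(0,1]$, $M\ge\operatorname{vol}(V)$, and $\ell\ge\max\{1+\log_2T,\ \ln(1/\tau)\}$.

Suppose we have a $(t,s)$-subsolution $h_{t,s}$ for each scale $t$ and vertex $s$. Its level sets are
$$S_{t,s,\theta}=\{u:h_{t,s}(u)>\theta\}.$$
Give $V\times[\tau,1]$ the measure $\mu=\deg(s)\,d\theta$. For each scale, fix a measurable set $\Omega_t\subseteq V\times[\tau,1]$ of allowed pairs, and define
$$\operatorname{cov}_t(v)=\mu\{(s,\theta)\in\Omega_t:v\in S_{t,s,\theta}\}.$$

Form a random partition as follows. Independently for each scale $t$, draw a Poisson process of intensity $6\mu$ on $\Omega_t$. Order all points by decreasing scale, breaking ties by $(s,\theta)$. Assign each vertex to the first point whose level set contains it. Vertices assigned to the same point form a part. Unassigned vertices become singletons.

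**Lemma 8.** Suppose that $\operatorname{vol}\{v:\operatorname{cov}_t(v)<1/4\}\le Mt/T$ for every scale $t$. Then the expected number of cut edges is at most $13M\ell^{3/2}/\sqrt T$.

*Proof.* **Step 1: a mean square bound.** Fix $t$, and write $h_s=h_{t,s}$ and $\bar h_s=\max(h_s,\tau)$. The pairs in $V\times[\tau,1]$ whose level set contains exactly one end of an edge $uv$ have measure
$$x_t(uv)=\sum_s\deg(s)\,|\bar h_s(u)-\bar h_s(v)|.$$

Put $\psi_s=\ln(\bar h_s/\tau)$, which takes values in $[0,\ell]$. Put
$$e_s(uv)=(h_s(u)-h_s(v))(\psi_s(u)-\psi_s(v))\ge0 .$$
Since $h_s$ is a subsolution,
$$t\sum_{uv\in E}e_s(uv)=t\langle\psi_s,Lh_s\rangle\le\langle\psi_s,(D+tL)h_s\rangle\le\psi_s(s)\le\ell. \tag{4}$$

Suppose $\bar h_s(u)>\bar h_s(v)$. Then $\bar h_s(u)=h_s(u)$, so
$$h_s(u)-h_s(v)\ge\bar h_s(u)-\bar h_s(v),\qquad \psi_s(u)-\psi_s(v)\ge\frac{\bar h_s(u)-\bar h_s(v)}{h_s(u)}.$$
Therefore every edge satisfies
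$$(\bar h_s(u)-\bar h_s(v))^2\le(h_s(u)+h_s(v))\,e_s(uv).$$

By (1) and the symmetry of $\Gamma_t$, we have $\sum_s\deg(s)(h_s(u)+h_s(v))\le2$. Cauchy–Schwarz gives $x_t(uv)^2\le2\sum_s\deg(s)e_s(uv)$. Summing over edges and using (4),
$$\sum_{uv\in E}x_t(uv)^2\le2\ell M/t. \tag{5}$$

**Step 2: few vertices reach small scales.** Let $y_t(v)$ be the probability that no point of scale greater than $t$ covers $v$. We also allow $t=1/2$, so $y_{1/2}(v)$ is the probability that $v$ is unassigned. Put $Y_t=\sum_v\deg(v)y_t(v)$.

We have $y_{t/2}(v)=y_t(v)e^{-6\operatorname{cov}_t(v)}$ and $e^{-3/2}<1/4$. So the hypothesis gives $Y_{t/2}\le Mt/T+Y_t/4$. As $Y_T\le M$, downward induction gives
$$Y_t\le4Mt/T. \tag{6}$$

**Step 3: the cut.** If $uv$ is cut, then either both ends are unassigned, or the first level set meeting $\{u,v\}$ contains exactly one of them. The first case contributes at most $Y_{1/2}/2\le M/T$ edges in expectation.

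Different scales are independent. So the second case occurs at scale $t$ with probability at most $6x_t(uv)\min\{y_t(u),y_t(v)\}$. Also
$$\sum_{uv\in E}\min\{y_t(u),y_t(v)\}^2\le Y_t/2 .$$
By Cauchy–Schwarz, (5) and (6), scale $t$ contributes at most
$$6\sqrt{2\ell M/t}\,\sqrt{2Mt/T}=12M\sqrt{\ell/T}.$$
There are at most $\ell$ scales, and the lemma follows. ∎

## 5. The exploration algorithm

All our testers use the following procedure. Its queries do not depend on the property being tested.

**Theorem 9.** There is an algorithm $\mathrm{Explore}(r,\varepsilon)$ that uses $O(r^7Q)$ queries and $\mathrm{poly}(r/\varepsilon)$ time. It either *fails*, or outputs a list of vertex sets together with their induced subgraphs. It has two guarantees.

(i) If $G$ is $K_r$-minor-free, it fails with probability at most $1/10$.

(ii) Let $G$ be arbitrary. Let $\mathcal A$ be any family of subsets of $V$ that contains the singletons and is closed under subsets. Suppose that, with probability at least $1/10$, the algorithm does not fail and outputs only members of $\mathcal A$. Then $V$ has a partition into members of $\mathcal A$ that cuts at most $\varepsilon dn$ edges.

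### Description

Let $p=\min\{1,\rho_r/d\}$ and $p'=\max\{p,\varepsilon/2\}$. By (F1), a $K_r$-minor-free graph has $\operatorname{vol}(V)\le pdn$.

**Stage 1.** Query $\lceil100/p'\rceil$ independent uniform slots. Fail if more than a $2p'$ fraction are nonempty. Otherwise, if $p\le\varepsilon/2$, output the empty list and stop.

For Stage 2, set
$$\ell=\lceil C_0\log_2(r/\varepsilon)\rceil,\qquad T=\text{the least power of two}\ \ge(52p/\varepsilon)^2\ell^3,\qquad B=100AdT\ell^2 .$$
Since $dp^2\le\rho_r$, we have $B\le\mathrm{poly}(r/\varepsilon)\,\ell^5$. We can therefore fix the absolute constant $C_0\ge1$ so that $\ell\ge1+\log_2B$.

**Stage 2.** For each scale $t\le T$, query $N_t=\lceil2T/(pt)\rceil$ independent uniform slots. For each nonempty one, say $(v,i)$, run this *trial*:

1. For $K=1,2,4,\dots$, compute $g_{t,K,v}$ and the weights $w(s)=\deg(s)(g_{t,K,v}(s)-1/K)_+$. Stop at the first $K$ with $\sum_sw(s)\ge1/2$. Call this value $\kappa=\kappa_t(v)$.
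2. Choose $s$ with probability proportional to $w(s)$. Compute $g_{t,\kappa,s}$ and add its support to the output list.

Fail as soon as the next value of $K$, plus the values $\kappa$ of all finished trials, exceeds $B$.

For the analysis, imagine that all trials are run to completion. They do terminate, since $\sum_s w(s)\ge1-2\operatorname{vol}(V)/K$. The outcomes for different slots are then independent, and Stage 2 fails exactly when $\sum\kappa>B$.

### Proof of Theorem 9

**Cost.** Stage 1 uses $O(1/\varepsilon)$ queries. Stage 2 samples $\sum_tN_t\le6T/p\le6dT$ slots. By Lemma 5, a trial that has reached the value $K$ costs at most $24K$ queries. So all trials together cost at most $24B$. Finally, $dp^2\le\rho_r^2/d$ gives
$$B=O\big(A\rho_r^2\ell^5/(d\varepsilon^2)\big)=O(r^7Q).$$
The time bound also follows from Lemma 5.

**Stage 1.** By Chebyshev's inequality, Stage 1 fails with probability at most $1/100$ if $\operatorname{vol}(V)\le p'dn$. It passes with probability at most $1/100$ if $\operatorname{vol}(V)>4p'dn$.

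**Proof of (i).** Consider a random slot at scale $t$, and set $\kappa=0$ if it is empty. It starts a trial at $v$ with probability $\deg(v)/(dn)$.

Let $K$ be a power of two. If $v$ is $(t,K)$-confined, then $\kappa_t(v)\le K$ by Lemma 5. So Proposition 6 gives $\Pr[\kappa>K]\le Adtp/K$. Also $\Pr[\kappa>0]\le p$. Summing over powers of two,
$$\mathbb E\min(\kappa,B)\le p+\sum_{K<B}K\Pr[\kappa>K]\le2\ell Adtp .$$
There are at most $\ell$ scales, and $N_t\le3T/(pt)$. So the expected sum of $\min(\kappa,B)$ over all slots is at most $6AdT\ell^2=0.06B$. By Markov's inequality, Stage 2 fails with probability at most $0.06$. This proves (i).

**Proof of (ii).** The hypothesis forces $\operatorname{vol}(V)\le4p'dn$. If $p\le\varepsilon/2$, then $G$ has at most $\varepsilon dn$ edges, and the partition into singletons works.

Otherwise apply Section 4 with
$$M=4pdn,\qquad\tau=1/B,\qquad h_{t,s}=\Gamma_t(s,\cdot),\qquad\Omega_t=\{(s,\theta):S_{t,s,\theta}\in\mathcal A\}.$$
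Call a trial *good* if $\kappa\le B$ and its output is in $\mathcal A$. We claim that
$$\operatorname{cov}_t(v)\ge\tfrac12\Pr[\text{a trial at }(t,v)\text{ is good}]. \tag{7}$$

To prove this, we may assume $\kappa=\kappa_t(v)\le B$. Take $s$ with $\operatorname{supp}g_{t,\kappa,s}\in\mathcal A$, and $\theta$ with $1/\kappa\le\theta<g_{t,\kappa,v}(s)$.

- We have $v\in S_{t,s,\theta}$, because $\Gamma_t(s,v)=\Gamma_t(v,s)\ge g_{t,\kappa,v}(s)>\theta$.
- Every $u\in S_{t,s,\theta}$ has $\Gamma_t(s,u)>1/\kappa$, and hence $g_{t,\kappa,s}(u)>0$. So $S_{t,s,\theta}\in\mathcal A$.

Each such $s$ therefore contributes at least $w(s)$ to $\operatorname{cov}_t(v)$. As $\sum_sw(s)\ge1/2$, this proves (7).

Now suppose that, at some scale, $U_t=\{v:\operatorname{cov}_t(v)<1/4\}$ has volume greater than $Mt/T$. Each slot at that scale starts a trial in $U_t$ with probability more than $4pt/T$. By (7), such a trial is good with probability less than $1/2$. So all trials are good with probability at most
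$$\exp(-2ptN_t/T)\le e^{-4}<1/10 .$$
This contradicts the hypothesis of (ii).

Hence Lemma 8 applies. Some outcome of its partition cuts at most $13M\ell^{3/2}/\sqrt T\le\varepsilon dn$ edges. Each part is a singleton or a subset of a member of $\mathcal A$, so it lies in $\mathcal A$. ∎

## 6. The testers

### Proof of Theorem 2

Let $\mathcal A=\{S:G[S]\in\mathcal P\}$. Deleting the cut edges of a partition into members of $\mathcal A$ leaves a graph in $\mathcal P$. So if $G$ is $\varepsilon$-far, the event "no failure, and all outputs in $\mathcal A$" has probability less than $1/10$, by Theorem 9(ii).

For the first statement, accept exactly on this event. Members of $\mathcal P$ are accepted with probability at least $9/10$, by Theorem 9(i).

For the second, reject only if some output is outside $\mathcal A$. Members of $\mathcal P$ are never rejected. A $K_r$-minor-free graph that is $\varepsilon$-far is rejected with probability at least $8/10$. ∎

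This already proves Theorem 1 when all forbidden minors are connected, as for planarity. A disconnected forbidden minor needs a further argument, because its components must be found disjointly.

### Proof of Theorem 1

Let $H_1,\dots,H_b$ be the forbidden minors, each with at most $r$ vertices. We may assume $b\ge1$, so members of $\mathcal P$ are $K_r$-minor-free. We may also assume that each $H_i$ has an edge, since otherwise all members have fewer than $r$ vertices.

A *type* is a pair $(i,C)$, where $C$ is a component of $H_i$ with at least one edge. Isomorphic components count as different types. Let $\nu$ be the number of types, and put
$$\delta=\frac1{10\nu(2\nu+1)},\qquad R=\lceil\delta^{-1}\ln(3\nu)\rceil\ge33 .$$

Every $K_r$-minor-free graph on $V$ of maximum degree at most $d$ has a vertex ordering in which at most $\lambda=\mathrm{poly}(r)\sqrt{dn}$ edges leave any prefix. To see this, apply (F3), list the components consecutively, and recurse inside each. A prefix splits at most one component at each level, so the bounds sum geometrically.

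**The tester.** Run $\mathrm{Explore}(r,\varepsilon/3)$ independently $R$ times. Let $X$ be the graph on $V$ formed by all edges seen. Reject if more than $R/2$ runs fail, or if $X\notin\mathcal P$.

We use this tester when $n>n_0$. Here $n_0=O(Q)$ is chosen so that, for $n>n_0$, we have $2\nu\lambda\le\varepsilon dn/3$ and $X$ has at least $r$ isolated vertices. When $n\le n_0$, read the whole graph and decide exactly, rejecting early if more than $\rho_rn$ nonempty slots appear. This takes $O(\rho_rn_0)$ queries.

All constants in these query bounds are polynomial in $r$ and $\nu$. To decide whether $X\in\mathcal P$, discard all but $r$ of its isolated vertices and use (F4).

**Completeness.** If $G\in\mathcal P$, then $X\in\mathcal P$. By Theorem 9(i) and Markov's inequality, the tester rejects with probability at most $1/5$.

**Soundness.** Let $G$ be $\varepsilon$-far. If a run fails with probability at least $3/4$, the tester rejects with probability at least $2/3$. The same holds if, with probability at least $1/10$, a run outputs a set whose induced subgraph has a $K_r$ minor. Assume neither is the case.

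Since $1/4-1/10\ge1/10$, Theorem 9(ii) applies to the family of sets that induce $K_r$-minor-free graphs. So deleting at most $\varepsilon dn/3$ edges of $G$ gives a $K_r$-minor-free graph $G'$. Order $V$ as above for $G'$. This ordering is used only in the analysis.

Call a type $(i,C)$ *frequent* in an interval $I$ of the ordering if, with probability at least $\delta$, a run outputs a set $S$ such that $G'[S\cap I]$ has a $C$ minor.

Scan the ordering from the left. Take the shortest interval, starting at the current position, in which some type not yet served is frequent. Let this interval *serve* one such type, and continue after it. Stop when no such interval exists. There are two cases.

*Case 1: all types of some $H_i$ are served.* Their intervals are disjoint. With probability at least $1-\nu(1-\delta)^R\ge2/3$, the graph $X$ contains a model of each of these components inside its own interval. Together with isolated vertices of $X$, these form an $H_i$ minor, so the tester rejects.

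*Case 2: every $H_i$ has an unserved type $(i,C_i)$.* Split the last vertex off each serving interval. Together with the remainder of the ordering, this divides $V$ into at most $2\nu+1$ intervals. No $(i,C_i)$ is frequent in any of them. This follows from the minimality of the serving intervals, the stopping rule, and the fact that $C_i$ has an edge.

Obtain $G''$ from $G'$ by deleting the edges between different intervals. There are at most $2\nu\lambda\le\varepsilon dn/3$ of them. Let
$$\mathcal A=\{S: G''[S]\text{ has no }C_i\text{ minor for any }i\}.$$
Each $C_i$ is connected, so any model of it in $G''$ lies in one interval. A run therefore outputs a set outside $\mathcal A$ with probability at most $\nu(2\nu+1)\delta=1/10$.

Theorem 9(ii) applies again. Deleting at most $\varepsilon dn/3$ further edges from $G''$ leaves a graph with no $C_i$ minor, and hence no $H_i$ minor, for every $i$. In total we have deleted at most $\varepsilon dn$ edges. This contradicts $\varepsilon$-farness, so Case 2 cannot occur. ∎

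## 7. The partition oracle

*Proof of Theorem 4.* We construct a partition whose expected cut is at most $2\varepsilon dn$. Replacing $\varepsilon$ by $\varepsilon/20$ and applying Markov's inequality then gives the theorem.

Use $p,\ell,T$ from Section 5. If $p\le\varepsilon/2$, the partition into singletons works. Otherwise put $K=AdT$, and use the partition of Section 4 with
$$M=4pdn,\qquad\tau=2/K,\qquad h_{t,s}=g_{t,K,s},\qquad\Omega_t=V\times[\tau,1].$$
The Poisson points with source $s$ are generated from $\deg(s)$ and a portion of the seed reserved for $s$.

By Lemma 5 and the symmetry of $\Gamma_t$,
$$\operatorname{cov}_t(v)=\sum_s\deg(s)\big(g_{t,K,s}(v)-2/K\big)_+\ge\sum_s\deg(s)\big(\Gamma_t(v,s)-3/K\big)_+ .$$
So confined vertices have coverage at least $1/2$. By Proposition 6, the other vertices have volume at most $Mt/T$. Lemma 8 bounds the expected cut by $\varepsilon dn$. By (1), every level set has volume at most $1/\tau=K/2$.

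To label $v$, compute $g_{t,K,v}$ at each scale. If $v\in S_{t,s,\theta}$, then
$$\theta<\Gamma_t(v,s)\le g_{t,K,v}(s)+1/K\le g_{t,K,v}(s)+\theta/2 .$$
So only points with $\theta<2g_{t,K,v}(s)$ can cover $v$. Call these its *candidates*. Their sources have known degrees, so they can be listed without further queries.

By (1), the number of candidates is Poisson with mean at most $12\ell$. It exceeds $72\ell$ with probability at most $2^{-72\ell}\le\varepsilon$. If it does, remove $v$ from its part and make it a singleton. This adds at most $\varepsilon dn$ to the expected cut.

Otherwise compute $g_{t,K,s}$ for each candidate. The label of $v$ is the first candidate that covers it, or $v$ itself if there is none. This takes $O(K\ell)$ queries.

To list the part of $v$, label the at most $K/2$ vertices of that candidate's level set. If connected parts are wanted, split the listed part into components, which cuts no further edges. ∎

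## 8. The lower bound

*Proof of Theorem 3.* Let $\Delta=\lfloor d/4\rfloor$ and $q=2^{48}$. Identify the field $\mathbb F_q$ with $\{1,\dots,q\}$.

**Graphs that encode words.** For $m\ge100$, take the $m\times m$ grid and call its vertices *hubs*. Replace each grid edge $xy$ by a *bundle*. A bundle has $\Delta$ *sites* $z_1,\dots,z_\Delta$, each adjacent to $x$ and $y$, with consecutive sites joined by a new path of length two. The resulting graph is planar and bipartite.

Attach a private odd cycle at each site, and count it as part of the site's bundle.

- Sites in the topmost vertical bundle of each column are *markers*. Their cycles have length $2(q+m)+1$.
- The other $N\le2\Delta m^2$ sites encode a word $w\in\mathbb F_q^N$. The cycle at site $z$ has length $2w_z+1$. We reserve $2q$ vertices for it and leave the unused ones isolated.

Call this graph $G_m(w)$. It is planar, with maximum degree at most $\max\{4\Delta,6\}\le d$. It has $n_m=O(\Delta m^2)$ vertices, independently of $w$. The answer to any query depends on at most one coordinate of $w$.

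**The code.** Put $k=\lfloor\Delta m^2/4\rfloor$ and $u=\lfloor\Delta m^2/8\rfloor$. Choose $N$ vectors $a_z\in\mathbb F_q^k$ such that any $u$ of them are linearly independent. This can be done greedily, since at most $2^Nq^u\le q^{\Delta m^2/6}<q^k$ vectors are excluded at each step.

Let $\mathcal C_m=\{(\langle a_z,x\rangle)_z:x\in\mathbb F_q^k\}$. Any $u$ coordinates of a uniform codeword are independent and uniform.

**The property.** Let $\mathcal P_d$ consist of the graphs in which every component is isomorphic to a subgraph of some $G_m(w')$ with $m\ge100$ and $w'\in\mathcal C_m$. This is a monotone additive class of planar graphs.

**Claim.** Let $m\ge100\Delta$ and let $w\in\mathbb F_q^N$ be uniform. With probability at least $0.99$, at least $\Delta m/4$ edges must be deleted to put $G_m(w)$ in $\mathcal P_d$.

*Proof.* Suppose that deleting fewer edges suffices. Call a site *intact* if its cycle and its two hub edges survive. Call a bundle *alive* if it has an intact site.

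Fewer than $m/4$ bundles are not alive. So some row, and at least $3m/4$ columns, consist of alive bundles. Let $Z$ be the set of bundles in this row and these columns. It is connected in the grid. Let $Z'\subseteq Z$ be the non-marker bundles that lost no edge. Then
$$|Z'|\ge\tfrac34m(m-2)-\tfrac14\Delta m\ge m^2/2 .$$

The intact sites of $Z$ lie in one component, and they include a marker. That component has an embedding $\varphi$ into some $G_{m'}(w')$ with $w'\in\mathcal C_{m'}$. The only odd cycles of the target are the attached ones. An intact site is the only vertex of degree above two on its cycle. So $\varphi$ maps each intact site to a site with the same cycle length. The marker forces $m'=m$.

Choose an intact site in each bundle of $Z$, and record which bundle contains its image. If two bundles share a hub, their chosen sites have a common neighbour. Their image bundles are therefore equal or share a hub, which leaves at most 7 choices for one given the other. With $e\le2m^2$ bundles in all, each connected $Z$ admits at most $e\,7^e$ such records.

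In a bundle of $Z'$, consecutive sites have three common neighbours. So they map to consecutive sites of a single bundle. The whole sequence of sites thus maps onto the sequence of the recorded bundle, forwards or backwards.

Hence $Z$, $Z'$, the record, the directions and $w'$ together determine $w$ on at least $\Delta m^2/2$ coordinates. By a union bound, the probability that $w$ matches any such data is at most
$$2^e\cdot2^e\cdot e\,7^e\cdot2^e\cdot q^{\Delta m^2/4}\cdot q^{-\Delta m^2/2}\le2m^2\,(56^2/2^{12})^{m^2}<0.01 .$$
This proves the claim.

**Indistinguishability.** For $n\ge n_m$, take $\lfloor n/n_m\rfloor$ copies of $G_m(w)$, all with the same $w$, and pad with isolated vertices. If $w\in\mathcal C_m$, this graph is in $\mathcal P_d$.

If $w$ is uniform and $m\ge100\Delta$, then with probability at least $0.99$ the graph needs at least $(n/2n_m)(\Delta m/4)\ge c_1n/m$ deletions, for an absolute $c_1>0$. Insertions do not help, by monotonicity. Choose $m=\lfloor c_1/(2\varepsilon d)\rfloor$, so that such a graph is $\varepsilon$-far. The condition $m\ge100\Delta$ holds when $\varepsilon\le c/d^2$ and $c$ is small enough.

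An adaptive algorithm making at most $u$ queries inspects at most $u$ coordinates of $w$. Its view therefore has the same distribution for a uniform codeword as for a uniform word. A tester would have to accept with probability at least $2/3$ in the first case and at most $1/3+0.01$ in the second. So every tester makes more than $u=\Omega(1/(d\varepsilon^2))$ queries. ∎
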